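\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rF}{r_{\rm PES}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\ol}[1]{\overline{#1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}{Claim}[proposition]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{question}[proposition]{Question}
\newtheorem{definition}[proposition]{Definition}
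\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\title[Periodic simplices of maximal dimension]{Periodic simplices of maximal dimension, abelian rank, and convex projective geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a discrete group acts convex cocompactly on a properly convex domain, and let $r\geq 2$ be the largest dimension of a properly embedded simplex in the convex core. We prove that some properly embedded simplex of dimension $r$ is preserved, with compact quotient, by a subgroup isomorphic to $\Zb^r$. This answers a question of Danciger--Gu\'eritaud--Kassel and gives a projective analogue of the Bangert--Schroeder theorem. We deduce that $r$ equals both the largest rank of a free abelian subgroup and the largest dimension of a quasi-flat. Our starting point is the slimness of simplices above the projective simplex rank, due to Islam--Rago.
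\end{abstract}

\maketitle

\section{Introduction}

Flats are the basic obstruction to hyperbolicity in non-positive curvature, and it is a classical problem to decide how much of them the fundamental group can see. In one direction, a free abelian subgroup of rank $k$ produces a periodic flat of dimension $k$. The converse is much harder. For closed locally symmetric spaces, periodic flats of maximal dimension exist by \cite{PR}. Bangert--Schroeder \cite{BS} proved the same for every closed real analytic manifold of non-positive curvature.

Convex projective manifolds share many features with non-positively curved ones, with properly embedded simplices in place of flats. Islam--Zimmer \cite{IZflat} showed that abelian subgroups produce periodic simplices. But a convex domain usually has a boundary of very low regularity, so the analytic methods of \cite{BS} are not available for the converse.

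In this paper, we prove the converse in every dimension and every rank, for all convex cocompact groups. Our substitute for analyticity is a form of higher-rank hyperbolicity found by Islam--Rago \cite{IR}: a simplex is uniformly slim as soon as its dimension exceeds that of all properly embedded simplices. They used it to construct coarse higher medians. We use it to prove a closing lemma.

\subsection*{Summary of the main results}
We first fix the setting. Then we state the results, outline the proof, and discuss earlier work.

\subsection{Convex cocompact groups and their simplices}
Let $\Omega\subset\Pb(\Rb^d)$ be a properly convex domain and let $\Gamma<\PGL_d(\Rb)$ be an infinite discrete group preserving it. Let $\Lambda\subset\partial\Omega$ be the set of accumulation points of all $\Gamma$-orbits in $\Omega$. The \emph{convex core} $\Cc$ is the intersection of $\Omega$ with the convex hull of $\Lambda$. Following \cite{DGK}, the action is \emph{convex cocompact} if $\Cc$ is non-empty and $\Cc/\Gamma$ is compact. This includes the case where $\Gamma$ \emph{divides} $\Omega$, that is, where $\Omega/\Gamma$ is compact. In that case $\Cc=\Omega$.

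A \emph{properly embedded simplex} (PES) in $\Cc$ is a relatively open projective simplex $S\subset\Cc$ whose boundary lies in $\partial\Omega$. As in \cite{IR}, the \emph{projective simplex rank} $\rF(\Cc)$ is the largest dimension of a PES in $\Cc$. By \cite[Theorem 1.15]{DGK}, $\Gamma$ is word hyperbolic if and only if $\rF(\Cc)=1$. Danciger--Gu\'eritaud--Kassel asked the following.

\begin{question}[{\cite[Question A.3]{DGK}}]\label{ques:DGK}
Suppose $\Gamma$ acts convex cocompactly on $\Omega$ and is not word hyperbolic. Is there, for some $k\geq2$, a maximal properly embedded $k$-simplex that is invariant under a subgroup isomorphic to $\Zb^k$?
\end{question}

\subsection{Periodic simplices of maximal dimension}
Our main result gives a positive answer, with the largest possible value of $k$.

\begin{theorem}[Section \ref{sec:proof_main}]\label{thm:main}
Suppose $\Gamma$ acts convex cocompactly on $\Omega$ and $r:=\rF(\Cc)\geq2$. Then there are an $r$-dimensional PES $S\subset\Cc$ and a subgroup of $\Gamma$, isomorphic to $\Zb^r$, that fixes the vertices of $S$ and acts cocompactly on $S$.
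\end{theorem}

We make no assumption of irreducibility, relative hyperbolicity, or regularity of $\partial\Omega$.

\subsection{Three notions of rank}
Theorem \ref{thm:main} leads to an algebraic and a coarse geometric description of the projective simplex rank.

\begin{theorem}[Section \ref{sec:proof_ranks}]\label{thm:ranks}
Suppose $\Gamma$ acts convex cocompactly on $\Omega$. Then the following numbers are equal:
\begin{enumerate}
\item $\rF(\Cc)$;
\item the largest $k$ such that $\Gamma$ contains $\Zb^k$;
\item the largest $k$ such that $\Rb^k$ embeds quasi-isometrically in $\Gamma$.
\end{enumerate}
\end{theorem}

So the largest rank of a free abelian subgroup is a quasi-isometry invariant among convex cocompact groups. Also, the projective simplex rank of the universal cover of a closed convex projective manifold depends only on the fundamental group. Together with \cite[Proposition 4.3]{IR}, Theorem \ref{thm:ranks} turns slimness into an algebraic property.

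\begin{corollary}
Suppose $\Gamma$ divides $\Omega$ and $1\leq k\leq\dim\Omega$. The compact $m$-simplices in $\Omega$ with $m>k$ are uniformly slim if and only if $\Gamma$ does not contain $\Zb^{k+1}$.
\end{corollary}

\subsection{From slim simplices to a closing lemma}
We work in the cone over $\Omega$, where an $r$-dimensional PES is spanned by a \emph{frame} $(v_0,\dots,v_r)$. The proof has four steps.

\begin{enumerate}
\item[(a)] Slimness bounds the length of a chain of faces. It follows that each frame has a unique dual frame, which measures the distance to other frames (Sections \ref{sec:prelim} and \ref{sec:completions}).
\item[(b)] We study linear sections of the cone that are swept out by translates of a cone $F$ containing $v_1,\dots,v_r$. We call them \emph{Siegel sections}. The apexes of these translates form a manifold along which $v_0$ can move (Section \ref{sec:siegel}).
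\item[(c)] If two such manifolds have a product structure and come very close without overlapping, then we construct a larger Siegel section. So nearby \emph{maximal} sections overlap (Sections \ref{sec:enlarging} and \ref{sec:overlap}).
\item[(d)] By (c), an element of $\Gamma$ that nearly closes up a simplex fixes an apex and induces an automorphism of $F$. As $F$ has rank $r-1$, induction provides the other vertices (Section \ref{sec:closing}).
\end{enumerate}

The cone $F$ does not come with a discrete group. For this reason we run the whole argument for closed families of cones.

\subsection{Earlier work}
Theorem \ref{thm:main} was known in several cases. For symmetric domains it follows from \cite{PR}. Benoist \cite{BenIV} proved it for divisible domains of dimension three, and Bobb \cite{Bobb} for divisible domains with a PES of codimension one. Islam--Zimmer proved it when the maximal simplices are isolated \cite{IZrel}, and when the faces in $\Lambda$ have dimension at most one \cite{IZone}. In these non-symmetric cases, every maximal simplex of dimension at least two is periodic. This fails in general: the domains of Blayac--Viaggi \cite{BV} contain continuous families of maximal simplices. In a different setting, Azuelos--Hagen \cite{AH} recently proved a closing theorem for quasi-flats in hierarchically hyperbolic groups.

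Several of our tools come from elsewhere. Lemma \ref{lem:slim} is the re-centering argument of \cite[Propositions 4.3 and 4.5]{IR}, which in turn builds on \cite{Benzecri,BenI}. Choosing a maximal higher-rank subspace, and enlarging it when it accumulates on itself, is in the spirit of \cite{BS} and of Margulis' work on the Oppenheim conjecture \cite{Mar}. Siegel sections are modeled on Vinberg's real Siegel domains \cite{Vin}. The use of sublevel sets of a convex function as balls for its Monge--Amp\`ere measure goes back to Caffarelli--Guti\'errez \cite{CG}. Step (d) follows the pattern of the Anosov closing lemma, and the centralizer argument in Section \ref{sec:proof_main} is classical.

\subsection{Naive convex cocompactness}
Step (c) uses that $\Lambda$ is a union of faces of $\ol\Omega$. So we do not treat groups that merely act cocompactly on some closed convex subset of $\Omega$.

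\subsection*{Notational conventions}
Vector spaces are real and finite-dimensional. Closed sets $Y_n$ \emph{converge} to $Y$ if each point of $Y$ is a limit of points $y_n\in Y_n$, and each accumulation point of such a sequence lies in $Y$. For vectors $v_0,\dots,v_r$ and a set of indices $I$, we write $v_I:=\sum_{i\in I}v_i$. We pass to subsequences without changing notation.

\section{Preliminaries on cones and frames}\label{sec:prelim}

\subsection{Cones}
A \emph{proper cone} in $V$ is a non-empty open convex cone $C$ whose closure contains no line. Let $C^\vee$ be the set of linear functionals that are non-negative on $C$. We write $x\leq y$ if $y-x\in\ol C$, and $x\preceq y$ if $x\leq My$ for some $M>0$. The Hilbert metric on $\Pb(C)$ is
\[
d([x],[y])=\tfrac12\log\inf\{\beta/\alpha:\ \alpha,\beta>0,\ \alpha x\leq y\leq\beta x\}.
\]
For proper cones, $C_n\to C$ means $\ol{C_n}\to\ol C$. We will use the following standard facts freely.

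\begin{fact}\label{fact:limits}
Suppose $C_n\to C$ are proper cones.
\begin{enumerate}
\item A compact subset of $C$ lies in $C_n$ for all large $n$. If $H_n\to H$ are affine subspaces and $H$ meets $C$, then $H_n\cap\ol{C_n}\to H\cap\ol C$.
\item If $0\leq y_n\leq x_n$ with respect to $C_n$ and $(x_n)$ is bounded, then so is $(y_n)$.
\item Let $x_n\to x\in C$ and let $C_n'\to C'$ be proper cones. If linear maps $T_n$ send $\ol{C_n}$ into $\ol{C_n'}$ and $(T_nx_n)$ is bounded, then $(T_n)$ is bounded. This applies in particular to functionals $T_n\in C_n^\vee$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Benzecri}]\label{fact:benzecri}
Given proper cones $C_n\subset V$ and points $x_n\in C_n$, there are $g_n\in\GL(V)$ such that, along a subsequence, $g_nC_n$ converges to a proper cone $C$ and $g_nx_n$ converges to a point of $C$.
\end{fact}

\begin{definition}
A \emph{pair} $(C,K)$ consists of a proper cone $C$ and a closed convex cone $K\subset\ol C$ that meets $C$, such that
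\begin{equation}\label{eqn:face_closed}
y\in K\setminus C\ \text{ and }\ 0\leq z\leq y\quad\Longrightarrow\quad z\in K.
\end{equation}
A \emph{chain of length $k$} is a sequence $y_1,\dots,y_k$ of non-zero vectors of $K$ with $y_i\not\preceq y_1+\dots+y_{i-1}$ for all $i$. An \emph{$r$-frame} is a tuple $s=(v_0,\dots,v_r)$ of vectors of $K$ such that $\sum_jv_j\in C$, while $\sum_{j\neq i}v_j\notin C$ for all $i$.
\end{definition}

Given an $r$-frame, supporting hyperplanes provide $f_0,\dots,f_r\in C^\vee$ with $f_i(v_j)=\delta_{ij}$. So a frame is linearly independent, is a chain in any order, and spans an $r$-dimensional PES.

\subsection{Slimness and chains}\label{sec:slim}
Suppose $\Gamma$ acts convex cocompactly on $\Omega$. Let $C$ be a proper cone over $\Omega$ and let $K\subset\ol C$ be the closed cone over $\ol\Cc$. We lift $\Gamma$ to matrices of determinant $\pm1$ that preserve $C$, and set $G:=\Rb_{>0}\cdot\Gamma$. Since $\Cc/\Gamma$ is compact, $\Cc$ is closed in $\Omega$ and $G$ acts cocompactly on $K\cap C$.

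\begin{lemma}[cf.\ \cite{DGK}]
$(C,K)$ is a pair.
\end{lemma}
\begin{proof}
Let $y\neq0$ and $z$ be as in \eqref{eqn:face_closed}. Fix $o\in K\cap C$ and $\varepsilon>0$, and set $z':=z+\varepsilon y$. The points $[o+nz']$ stay at bounded distance from the points $[o+ny]\in\Cc$. So $[o+nz']=\gamma_np_n$ with $\gamma_n\in\Gamma$ and, along a subsequence, $p_n\to p\in\Omega$. Then $d(\gamma_np,\gamma_np_n)\to0$, which gives $\gamma_np\to[z']$. Thus $[z']\in\Lambda\subset\ol\Cc$. Now let $\varepsilon\to0$.
\end{proof}

The next lemma is the form in which we use the slimness theorem of \cite{IR}. That theorem is stated for quasi-homogeneous domains, so we include the argument.

\begin{lemma}\label{lem:slim}
Let $r=\rF(\Cc)$.
\begin{enumerate}
\item There is $M>0$ such that, whenever $y_0,\dots,y_{r+1}\in K$ have sum in $C$, some index $i$ satisfies $y_i\leq M\sum_{j\neq i}y_j$.
\item $(C,K)$ has no chain of length $r+2$.
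\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise, take a counterexample for each $M=n$. After applying elements of $G$, the sums converge in $C$ and the tuples converge to some $(v_0,\dots,v_{r+1})$. If $\sum_{j\neq i}v_j\in C$, then $M\sum_{j\neq i}v_j-v_i\in C$ for some $M$. This is an open condition, so it contradicts our choice. Hence the limit is an $(r+1)$-frame, contrary to the definition of $r$.

(2) Let $y_0,\dots,y_{r+1}$ be a chain. After adding a vector of $K\cap C$ to the last term, we may assume that the sum lies in $C$. We choose $t_0,t_1,\dots>0$ successively so that, for each $l$,
\[
t_iy_i\not\leq M\sum_{j\leq l,\ j\neq i}t_jy_j\qquad\text{for all }i\leq l.
\]
The condition for $i=l$ holds for any $t_l>0$, by the definition of a chain. The conditions for $i<l$ are open, so they persist if $t_l$ is small. The vectors $t_iy_i$ contradict (1).
\end{proof}

\subsection{Admissible families and re-centering}

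\begin{definition}
Let $r\geq1$. A $\GL(V)$-invariant set $\Kc$ of pairs in $V$ is an \emph{admissible family of rank $r$} if the following hold.
\begin{enumerate}
\item[(A1)] No pair in $\Kc$ has a chain of length $r+2$, and some pair has an $r$-frame.
\item[(A2)] Suppose $(C_n,K_n)\in\Kc$, $C_n\to C$ and $K_n\to K$. If some $r$-frames of $(C_n,K_n)$ converge to a tuple with sum in $C$, then $(C,K)\in\Kc$.
\item[(A3)] If $r=1$, then $K=\ol C$ for all $(C,K)\in\Kc$.
\end{enumerate}
\end{definition}

The limiting tuple in (A2) is again an $r$-frame, by Fact \ref{fact:limits}(1).

\begin{example}\label{ex:ambient}
Let $(C,K)$ be as in Section \ref{sec:slim}, with $r=\rF(\Cc)\geq2$. Then its $\GL_d(\Rb)$-orbit is admissible of rank $r$. Indeed, (A1) follows from Lemma \ref{lem:slim}. For (A2), suppose $g_nC\to C'$ and $g_nx_n\to x'\in C'$ with $x_n\in K\cap C$. Using $G$, we may assume that $x_n$ converges in $C$. Then $(g_n)$ and $(g_n^{-1})$ are bounded, so the limit lies in the orbit.
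\end{example}

\emph{From now until the end of Section \ref{sec:closing_section}, we fix an admissible family $\Kc$ of rank $r$.} All pairs belong to $\Kc$, and a \emph{frame} is an $r$-frame. The group $A:=\Rb_{>0}^{r+1}$ acts on frames by rescaling the vectors. Note that
\begin{equation}\label{eqn:long_chain}
\text{every chain of length $r+1$ has its sum in $C$,}
\end{equation}
since otherwise we could append a vector of $K\cap C$ to it.

Given framed pairs $(C_n,K_n,s_n)$, Fact \ref{fact:benzecri} and (A2) provide $g_n\in\GL(V)$ such that a subsequence of $g_n(C_n,K_n,s_n)$ converges to a framed pair $(C^\infty,K^\infty,s^\infty)$. We call this \emph{re-centering at $s_n$}. We always arrange that the images of any subspaces under consideration converge too.

\begin{observation}\label{obs:h}
Suppose $(C_n,K_n,s_n)$ converges, and re-center at the frames obtained from $s_n$ by multiplying the vectors indexed by $I$ by numbers $T_n\to\infty$. Then $(g_n)$ is bounded. If the original sequence is constant, equal to $(C,K,s)$, then any limit $h$ of $(g_n)$ satisfies:
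\begin{enumerate}
\item $h(v_i)=0$ for $i\in I$, and $h(v_j)=v_j^\infty$ for $j\notin I$;
\item $0\leq h(y)\preceq\sum_{j\notin I}v_j^\infty$ for all $y$ in the closure of $C+\Rb v_I$;
\item every $\lambda\in C^\vee$ with $\lambda(v_I)=0$ vanishes on $\ker h$.
\end{enumerate}
\end{observation}
\begin{proof}
Boundedness follows from Fact \ref{fact:limits}(3), and (1) is clear. Part (2) holds because $h(\ol C)\subset\ol{C^\infty}$ and every $y\in V$ satisfies $y\preceq\sum_jv_j$. For (3), the functionals $\lambda\circ g_n^{-1}$ are bounded by Fact \ref{fact:limits}(3). Any limit $\lambda^\infty$ of them satisfies $\lambda=\lambda^\infty\circ h$.
\end{proof}

\subsection{Dual frames}

\begin{lemma}\label{lem:dual}
Let $(v_0,\dots,v_r)$ be a frame of $(C,K)$ and let $f_i\in C^\vee$ satisfy $f_i(v_j)=\delta_{ij}$.
\begin{enumerate}
\item If $y\in K$ and $f_j(y)=0$ for all $j\notin I$, then $y\preceq v_I$. In particular, $\sum_if_i$ is positive on $K\setminus\{0\}$.
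\item Each $v_i$ is extreme: if $0\leq y\preceq v_i$, then $y$ is a multiple of $v_i$.
\item Each element of $C^\vee$ that vanishes on all $v_j$, $j\neq i$, is a multiple of $f_i$. Hence $f_i$ is unique and depends continuously on the framed pair.
\item Let $i\in I$ and suppose $\lambda\in C^\vee$ vanishes on $v_j$ for all $j\in I\setminus\{i\}$. Then $\lambda(y)=\lambda(v_i)f_i(y)$ whenever $0\leq y\preceq v_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise the vectors $v_i$ with $i\in I$, followed by $y$, followed by the remaining $v_j$, form a chain of length $r+2$.

(2) Otherwise the face $\{y:0\leq y\preceq v_i\}$ of $\ol C$ has dimension at least two. Take $y\neq0$ in its relative boundary. Then $v_i\not\preceq y$, and $y\in K$ by \eqref{eqn:face_closed}. So $y,v_i$, followed by the remaining $v_j$, is a chain of length $r+2$.

(3) Apply Observation \ref{obs:h} with $I=\{j:j\neq i\}$. By part (2) for the limiting frame, $h$ has rank one. All the functionals in question vanish on the hyperplane $\ker h$, so they are proportional. Continuity follows from uniqueness and Fact \ref{fact:limits}(3).

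(4) Re-center at the frames obtained by dividing each $v_j$, $j\notin I$, by $n$. The sequences $g_ny$ and $\lambda\circ g_n^{-1}$ are bounded. Let $y^\infty$ and $\lambda^\infty$ be limits. Then $\lambda^\infty$ vanishes on $v_j^\infty$ for all $j\neq i$, so $\lambda^\infty=\lambda(v_i)f_i^\infty$ by (3). Also $f_i\circ g_n^{-1}\to f_i^\infty$. Evaluating at $y^\infty$ gives the result.
\end{proof}

We call $(f_0,\dots,f_r)$ the \emph{dual frame}. By (1) and (3), along a convergent sequence of framed pairs, vectors $y_n\in K_n$ are bounded as soon as the dual frames are bounded on them.

\section{Moving one vertex of a frame}\label{sec:completions}

Fix a framed pair $(C,K,s)$ and set
\[
X:=\{z\in K:\ f_0(z)=1\text{ and }(z,v_1,\dots,v_r)\text{ is a frame}\}.
\]
For $z\in X$, let $(f_0,f_1^z,\dots,f_r^z)$ be the dual frame of $(z,v_1,\dots,v_r)$. For $z,w\in X$ and $1\leq j\leq r$, set
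\[
\rho_j(z,w):=f_j^z(w),\qquad f^z:=\sum_{j=1}^rf_j^z,\qquad\rho(z,w):=f^z(w).
\]
Replacing $v_j$ by $tv_j$, for some $j\geq1$, preserves $X$ and divides $\rho_j$ by $t$. Replacing $v_0$ by $t^{-1}v_0$ replaces $X$ by $t^{-1}X$ and divides every $\rho_j$ by $t$.

Let $\pi_j$ be the quotient map of $V$ by the subspace $\bigcap_{z,w\in X}\ker(f_j^z-f_j^w)$, and let $\pi:=(\pi_1,\dots,\pi_r)$. These linear maps serve as coordinates on $X$.

\begin{lemma}\label{lem:coordinates}
Let $z,w\in X$.
\begin{enumerate}
\item If $0\leq y\preceq v_1+\dots+v_r$, then $\pi(y)=0$.
\item $\rho_j(z,w)=0\iff f_j^z=f_j^w\iff\pi_j(z)=\pi_j(w)$. Moreover, $\rho_j(z,w)$ depends only on $\pi_j(z)$ and $\pi_j(w)$.
\item $\pi$ is injective on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemma \ref{lem:dual}(4) with $I=\{1,\dots,r\}$.

The first equivalence in (2) is Lemma \ref{lem:dual}(3). Suppose $\rho_j(z,w)=0$. Then $w\preceq z+\sum_{i\neq0,j}v_i$ by Lemma \ref{lem:dual}(1). So Lemma \ref{lem:dual}(4) gives $f_j^u(w)=f_j^u(z)f_0(w)=f_j^u(z)$ for every $u\in X$. In particular $\pi_j(z)=\pi_j(w)$. The converse follows from the identity
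\begin{equation}\label{eqn:symmetrized}
(f_j^z-f_j^w)(w-z)=\rho_j(z,w)+\rho_j(w,z).
\end{equation}
The argument just given also proves the last assertion of (2). Finally, (3) follows from (2) and Lemma \ref{lem:dual}(1),(2).
\end{proof}

\begin{lemma}\label{lem:windows}
Suppose $(C_n,K_n,s_n)\to(C,K,s)$, $z_n\in X_n$, and $\rho(v_{0,n},z_n)$ is bounded. Then, along a subsequence, $z_n\to z\in X$ and $f_j^{z_n}\to f_j^z$ for all $j$.
\end{lemma}
\begin{proof}
The dual frames are bounded on $z_n$, so we may assume $z_n\to z\in K$. As $f_0(z)=1$, the sequence $v_1,\dots,v_r,z$ is a chain. By \eqref{eqn:long_chain} its sum lies in $C$. Being a limit of frames, $(z,v_1,\dots,v_r)$ is therefore a frame. Now apply Lemma \ref{lem:dual}(3).
\end{proof}

\begin{lemma}\label{lem:quasimetric}
There is $L\geq1$ such that $\rho(z,w)\leq L\max\{\rho(u,z),\rho(u,w)\}$ for all $u,z,w\in X$. In particular, $\rho(z,u)\leq L\rho(u,z)$.
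\end{lemma}
\begin{proof}
Consider any $u_n,z_n,w_n\in X$ with $\tau_n:=\max\{\rho(u_n,z_n),\rho(u_n,w_n)\}>0$. Re-center at $(\tau_n^{-1}u_n,v_1,\dots,v_r)$. Lemma \ref{lem:windows}, applied to $\tau_n^{-1}g_nz_n$ and $\tau_n^{-1}g_nw_n$, shows that a subsequence of $\rho(z_n,w_n)/\tau_n$ has a finite limit.
\end{proof}

\section{Siegel sections}\label{sec:siegel}

\subsection{Definition and first properties}

\begin{definition}
A \emph{Siegel section} of a framed pair $(C,K,s)$ consists of subspaces $E\subset W$ of $V$ such that:
\begin{enumerate}
\item $v_0\in W$, $\ v_1,\dots,v_r\in E\subset\ker f_0$, and $\ol C\cap W\subset K$;
\item for each $x\in W$ with $f_0(x)=1$, the slice $\ol C\cap(x+E)$ is a translate $\alpha(x)+F$ of the cone $F:=\ol C\cap E$.
\end{enumerate}
We call $F$ the \emph{fiber}, the set $Z$ of all points $\alpha(x)$ the \emph{apex set}, and $\dim W-\dim E-1$ the \emph{width}.
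\end{definition}

The projection to $W/E$ identifies $Z$ with the affine hyperplane $\{f_0=1\}$. We use this to regard $Z$ as an affine space, whose dimension is the width.

\begin{example}
The span of a frame, with $E$ spanned by $v_1,\dots,v_r$, is a Siegel section of width $0$. If $C$ is the cone of positive definite symmetric matrices of size $r+1$, we may take $W=V$ and let $E$ consist of the matrices with zero first row. The width is $r$, the apexes have rank one, and $x-\alpha(x)$ is the Schur complement of the first entry of $x$.
\end{example}

By Lemma \ref{lem:dual}(3) and convex duality,
\begin{equation}\label{eqn:halfspace}
C+\Rb(v_1+\dots+v_r)=\{f_0>0\}.
\end{equation}
So every slice meets $C$. Hence $F$ has non-empty interior $F^\circ$ in $E$, and $C\cap(z+E)=z+F^\circ$ for all $z\in Z$. We record three consequences.
\begin{itemize}
\item If $z\in Z$ and $w_1,\dots,w_r\in F$, then $(z,w_1,\dots,w_r)$ is a frame if and only if $(w_1,\dots,w_r)$ is an $(r-1)$-frame of $(F^\circ,F)$. In that case $(W,E)$ is also a Siegel section for this frame and for its rescalings.
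\item Since $v_0$ is extreme, $v_0\in Z$. Therefore $Z\subset X$.
\item By Lemmas \ref{lem:dual}(1) and \ref{lem:coordinates}(1), $\pi(E)=0$. So $\pi$ restricts to an injective affine map on $Z$.
\end{itemize}
Also, each $\lambda\in C^\vee$ is a convex function on $Z$, because $\lambda(z)$ is the minimum of $\lambda$ on the slice through $z$.

\begin{lemma}\label{lem:siegel_closed}
Suppose $(C_n,K_n,s_n)\to(C,K,s)$, and let $(W_n,E_n)$ be Siegel sections converging to $(W,E)$. Then $(W,E)$ is a Siegel section, $F_n\to F$, and $\alpha_n(x_n)\to\alpha(x)$ whenever $x_n\to x$.

In particular $Z_n\to Z$. Likewise, $k$-dimensional affine subspaces of $Z_n$ through $v_{0,n}$ subconverge to a $k$-dimensional affine subspace of $Z$.
\end{lemma}
\begin{proof}
Condition (1) passes to the limit by Fact \ref{fact:limits}(1). Let $x_n\in W_n$ satisfy $f_{0,n}(x_n)=1$ and $x_n\to x$. Using \eqref{eqn:halfspace}, we add a fixed multiple of $v_{1,n}+\dots+v_{r,n}$ to $x_n$ so that $x\in C$. Then the slices $\alpha_n(x_n)+F_n$ converge to $\ol C\cap(x+E)$. Since $0\leq\alpha_n(x_n)\leq x_n$, the apexes are bounded. If $z$ is any limit of them, then $\ol C\cap(x+E)$ is a cone with apex $z$. Its recession cone is $\ol C\cap E=F$, so it equals $z+F$. This determines $z$ and proves all the assertions.
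\end{proof}

\subsection{Split sections}

\begin{definition}
A Siegel section is \emph{split} if $\pi(Z)=\pi_1(Z)\times\dots\times\pi_r(Z)$.
\end{definition}

This property is unaffected by rescaling the frame or by moving $v_0$ inside $Z$. Below, a Siegel section is understood to include its framed pair.

\begin{lemma}\label{lem:split}
A limit of split Siegel sections is split. Every non-empty, closed, $(\GL(V)\times A)$-invariant set of Siegel sections contains a split one.
\end{lemma}
\begin{proof}
Let $Z_n\to Z$ with each $Z_n$ split, and let $z^1,\dots,z^r\in Z$. Take $z_n^j\in Z_n$ converging to $z^j$, and $z_n\in Z_n$ with $\pi_j(z_n)=\pi_j(z_n^j)$ for all $j$. Then $\rho_j(v_{0,n},z_n)=\rho_j(v_{0,n},z_n^j)$ is bounded. So $z_n$ subconverges to some $z\in Z$, and $\rho_j(z^j,z)=0$ for all $j$. Thus $Z$ is split.

For the second assertion, let $R_j$ be the kernel of $\pi_j$ in the vector space of translations of $Z$. Thus $v_0+R_j=\{z\in Z:f_j(z)=0\}$. By Lemma \ref{lem:siegel_closed}, $\dim R_j$ cannot decrease in a limit. Choose a section in the given set for which $\sum_j\dim R_j$ is maximal.

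Fix $j$ and let $B_j:=\bigcap_{i\neq0,j}R_i$. Let $Y\subset Z$ be an affine subspace through $v_0$ whose direction is complementary to $B_j$. Re-center at the frames obtained by dividing each $v_i$, $i\neq0,j$, by $n$. If $z_n\in Y$ and $g_nz_n$ converges, then $\sum_{i\neq0,j}f_i(z_n)\to0$. This sum is a non-negative convex function on $Y$ that vanishes only at $v_0$. So $z_n\to v_0$ and $f_j(z_n)\to0$. Thus $f_j^\infty$ vanishes on the limit of $g_nY$. By maximality,
\[
\dim R_j=\dim R_j^\infty\geq\dim Z-\dim B_j.
\]
As $\pi$ is injective on $Z$, we have $R_j\cap B_j=0$. So $B_j$ is a complement of $R_j$. Translating along $B_j$ therefore gives $\pi_j$ any value in $\pi_j(Z)$, without changing the other coordinates. Since $j$ was arbitrary, the section is split.
\end{proof}

\section{Enlarging Siegel sections}\label{sec:enlarging}

In this section, we combine two Siegel sections into a wider one. The construction first yields a curved family of frames, which we then straighten by re-centering.

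\subsection{Sheets}
Let $O\subset\Rb^k$ be open and convex, and let $z:O\to X$ be continuous and injective. We abbreviate $\rho(z(b),z(b'))$ to $\rho(b,b')$.

\begin{definition}
The map $z$ is a \emph{sheet of dimension $k$} if:
\begin{enumerate}
\item[(S1)] $\pi\circ z$ is affine;
\item[(S2)] for each $b\in O$ there is a linear map $D:\Rb^k\to V$ such that, as $\xi\to0$,
\[
z(b+\xi)=z(b)+D\xi+O\big(\rho(b,b+\xi)+|\xi|^2\big).
\]
\end{enumerate}
\end{definition}

Assume only (S1), and set $\psi(b):=f^{v_0}(z(b))$. The functional $f^{v_0}-f^{z(b)}$ factors through $\pi$. So $\psi-\rho(b,\cdot)$ is an affine function, and it depends continuously on $b$. Moreover $\rho(b,\cdot)$ is non-negative and vanishes only at $b$. Hence $\psi$ is strictly convex and has a continuous choice of subgradients. So $\psi$ is $C^1$, and
\begin{equation}\label{eqn:bregman}
\rho(b,b')=\psi(b')-\psi(b)-\nabla\psi(b)\cdot(b'-b).
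\end{equation}

\begin{lemma}\label{lem:apex_sheet}
The apex set of a Siegel section, with its affine parametrization, is a sheet.
\end{lemma}
\begin{proof}
Write the apexes as $z(b)=v_0+b+q(b)$, where $b$ ranges over a complement of $E$ in $W\cap\ker f_0$ and $q(b)\in E$. Since $\ol C$ is convex, $\ell\circ q$ is convex for every $\ell\in F^\vee$. In particular $z$ is continuous. We have already seen that (S1) holds.

The functional $\ell_0:=f^{v_0}|_E$ is positive on $F\setminus\{0\}$. The function $\ell_0\circ q$ differs from $\psi$ by a linear function, so it is differentiable. Given $\ell\in F^\vee$, we have $\ell_0-\varepsilon\ell\in F^\vee$ for small $\varepsilon>0$. Two convex functions with a differentiable sum are both differentiable, so $\ell\circ q$ is differentiable. Thus $q$ is differentiable. By convexity, the remainder $q(b+\xi)-q(b)-dq_b(\xi)$ lies in $F$. By \eqref{eqn:bregman}, $\ell_0$ takes the value $\rho(b,b+\xi)$ on it. This gives (S2).
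\end{proof}

\subsection{From sheets to Siegel sections}
For $y\in\ol C$, set $y^\perp:=\{\lambda\in C^\vee:\lambda(y)=0\}$. This is the cone dual to $C+\Rb y$.

\begin{proposition}\label{prop:straighten}
Let $z:O\to X$ be a sheet of dimension $k$. For a dense set of $b\in O$, some framed pair in $\Kc$ has a Siegel section $(W,E)$ of width $k$ with $\dim E\geq\dim z(b)^\perp$.
\end{proposition}

\begin{proof}
We first select the points $b$.

\begin{claim}\label{claim:good_point}
A dense set of points $b\in O$ has the following two properties.
\begin{enumerate}
\item[(a)] $|\xi|^2=O(\rho(b,b+\xi))$ as $\xi\to0$.
\item[(b)] If $\tau_n\to0$ and $\rho(b,b_n)=O(\tau_n)$, then there are $b_n'\in O$ with $\rho(b_n,b_n')=o(\tau_n)$ and $z(b_n')^\perp\to z(b)^\perp$.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of the claim]
We may assume $k\geq1$. The map $\nabla\psi$ is continuous and injective, so it is a homeomorphism onto an open set. Let $\mu$ be the pull-back of Lebesgue measure under $\nabla\psi$. It has full support, and we show that $\mu$-almost every $b$ works. Let $\psi^*$ be the Legendre transform of $\psi$.

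By Alexandrov's theorem, $\psi^*$ is twice differentiable at $\beta:=\nabla\psi(b)$ for $\mu$-almost every $b$. For such $b$, there is $M>0$ with $\psi^*(\beta+\eta)\leq\psi^*(\beta)+b\cdot\eta+M|\eta|^2$ for small $\eta$. Take $\eta=\xi/2M$ in the inequality $\psi(b+\xi)\geq(\beta+\eta)\cdot(b+\xi)-\psi^*(\beta+\eta)$. This gives $\rho(b,b+\xi)\geq|\xi|^2/4M$, which is (a).

For (b), consider the open sets $\Bc(b,\tau):=\{b':\rho(b',b)<\tau\}$. By Lemma \ref{lem:quasimetric} they are the balls of a quasi-metric. By \eqref{eqn:bregman}, $\rho(b',b)=\psi(b)+\psi^*(\beta')-\beta'\cdot b$ is a convex function of $\beta'=\nabla\psi(b')$. So, for $M\geq1$, locally uniformly in $b$ and for small $\tau$,
\[
\mu(\Bc(b,M\tau))\leq M^k\mu(\Bc(b,\tau)).
\]
Thus $\mu$ is locally doubling. The density theorem for such balls \cite[Chapter I, \S3]{Stein} says that, for any Borel set $\Sigma$ and $\mu$-almost every $b\in\Sigma$, the proportion of $\Bc(b,\tau)$ covered by $\Sigma$ tends to $1$ as $\tau\to0$.

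The map $b\mapsto z(b)^\perp$ is upper semicontinuous, hence Borel. By Lusin's theorem, $\mu$-almost every $b$ is therefore a density point of a compact set $\Sigma\ni b$ on which this map is continuous. Fix such a $b$ and suppose $\rho(b,b_n)=O(\tau_n)$. For each $\varepsilon>0$, the ball $\Bc(b_n,\varepsilon\tau_n)$ fills a definite proportion of a ball of radius $O(\tau_n)$ around $b$. So it meets $\Sigma$ for large $n$. A diagonal argument gives points $b_n'\in\Sigma$ as in (b).
\end{proof}

Fix $b$ as in the claim, and let $D$ be given by (S2). By \eqref{eqn:bregman}, $D$ is the derivative of $z$ at $b$. Choose $\tau_n\to0$ and re-center at $(\tau_n^{-1}z(b),v_1,\dots,v_r)$. Let $h=\lim g_n$ be as in Observation \ref{obs:h}.

\begin{claim}\label{claim:window}
If $\xi_n\in\Rb^k$ and the sequence $\tau_n^{-1}g_nD\xi_n$ is bounded, then $b+\xi_n\in O$ for large $n$, and $\rho(b,b+\xi_n)=O(\tau_n)$.
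\end{claim}
\begin{proof}[Proof of the claim]
Set $\varphi_n(t):=\rho(b,b+t\xi_n)$. The sets $\{\rho(b,\cdot)\leq\tau\}$ shrink to $b$ as $\tau\to0$. So we need only consider those $n$ for which $\varphi_n(\theta_n)=\tau_n$ for some $\theta_n\in(0,1)$. Put $w_n:=z(b+\theta_n\xi_n)$. By Lemma \ref{lem:windows}, the functionals $(f^{z(b)}-f^{w_n})\circ g_n^{-1}$ are bounded. Using \eqref{eqn:symmetrized} and (S1), we get
\[
\tau_n\leq(f^{z(b)}-f^{w_n})(w_n-z(b))=\theta_n(f^{z(b)}-f^{w_n})(D\xi_n)=O(\theta_n\tau_n).
\]
Thus $\theta_n$ is bounded away from $0$. By \eqref{eqn:bregman} and Lemma \ref{lem:quasimetric},
\[
t\varphi_n'(t)-\varphi_n(t)=\rho(b+t\xi_n,b)\leq L\varphi_n(t).
\]
So $\varphi_n(t)\leq(t/\theta_n)^{L+1}\tau_n$ for $t\geq\theta_n$, as long as $b+t\xi_n\in O$. For large $n$ this keeps $b+t\xi_n$ near $b$ up to $t=1$, and the claim follows.
\end{proof}

Applied to constant sequences, Claim \ref{claim:window} shows that $D$ is injective. Set
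\[
B:=\lim g_nD(\Rb^k),\qquad E:=h(V),\qquad W:=\Rb v_0^\infty+B+E.
\]
Then $\dim B=k$ and $B\subset\ker f_0^\infty$. By Observation \ref{obs:h}, $E$ contains $v_1^\infty,\dots,v_r^\infty$ and is spanned by vectors $y$ with $0\leq y\preceq v_1^\infty+\dots+v_r^\infty$. The same observation gives $\dim E\geq\dim z(b)^\perp$.

Let $\zeta\in B$ and write $\zeta=\lim\tau_n^{-1}g_nD\xi_n$. By (S2) and the two claims,
\begin{equation}\label{eqn:expansion}
\tau_n^{-1}g_nz(b+\xi_n)=\tau_n^{-1}g_nz(b)+\tau_n^{-1}g_nD\xi_n+g_ne_n,
\end{equation}
where $|e_n|=O(\rho(b,b+\xi_n)/\tau_n)=O(1)$. By Lemma \ref{lem:windows}, the left side subconverges to a point
\[
w\in X^\infty\cap(v_0^\infty+\zeta+E).
\]
Suppose for a moment that $\zeta\in E$. Then $w=v_0^\infty$ by Lemma \ref{lem:coordinates}(1),(3). So $\rho(b,b+\xi_n)=o(\tau_n)$ and $e_n\to0$, and \eqref{eqn:expansion} gives $\zeta=0$. Hence $B\cap E=0$, and $\dim W-\dim E-1=k$.

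It remains to compute the slice through $w$, for arbitrary $\zeta$. Apply Claim \ref{claim:good_point}(b) to $b_n=b+\xi_n$. Since $\rho(b_n,b_n')=o(\tau_n)$, we also have $\tau_n^{-1}g_nz(b_n')\to w$. Suppose $y\in V$ and $w+h(y)\in C^\infty$. Then $\tau_n^{-1}z(b_n')+y\in C$ for large $n$. So all elements of $z(b_n')^\perp$ are non-negative on $y$. In the limit, the same holds for $z(b)^\perp$. Thus $y$ lies in the closure of $C+\Rb z(b)$, and $h(y)\geq0$ by Observation \ref{obs:h}(2).

Setting $F:=\ol{C^\infty}\cap E$, we have shown that $C^\infty\cap(w+E)\subset w+F$. As $w+E$ meets $C^\infty$, it follows that $\ol{C^\infty}\cap(w+E)=w+F$. Finally $w\in K^\infty$, and $F\subset K^\infty$ by \eqref{eqn:face_closed}. So $\ol{C^\infty}\cap W\subset K^\infty$, and $(W,E)$ is the required Siegel section.
\end{proof}

\subsection{From two Siegel sections to a wider one}

\begin{proposition}\label{prop:enlarge}
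Let $Z,Z'\subset X$ be the apex sets of two split Siegel sections of the same pair, with the same vectors $v_1,\dots,v_r$. Suppose that
\[
\pi_1(Z')\not\subset\pi_1(Z)\qquad\text{and}\qquad\pi_j(Z)\subset\pi_j(Z')\ \text{ for }j\geq2.
\]
Then some framed pair in $\Kc$ has a Siegel section of width $\dim Z+1$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:straighten}, it suffices to construct a sheet of dimension $\dim Z+1$.

Let $\beta_0,\dots,\beta_m$ be an affine basis of $\pi_1(Z)$, and pick $\beta_{m+1}\in\pi_1(Z')\setminus\pi_1(Z)$. The affine space $Y:=\{c\in Z:\pi_1(c)=\beta_0\}$ has dimension $\dim Z-m$. Both sections are split, so for each $c\in Y$ there are points $u_0(c),\dots,u_m(c)\in Z$ and $u_{m+1}(c)\in Z'$ with
\[
\pi_1(u_i(c))=\beta_i,\qquad\pi_j(u_i(c))=\pi_j(c)\quad(j\geq2).
\]
They depend continuously on $c$, and for all $c,c'\in Y$,
\begin{equation}\label{eqn:relations}
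u_0(c)=c,\qquad\rho_1(u_i(c),u_i(c'))=0,\qquad\rho_j(c,u_i(c))=0\quad(j\geq2).
\end{equation}
Define $\iota_c:\Rb\times\Rb^{m+2}\to V$ by $\iota_c(a,p):=av_1+\sum_ip_iu_i(c)$. This map is injective because the $\beta_i$ are affinely independent. So $Q_c:=\iota_c^{-1}(\ol C)$ is a closed convex cone that contains the positive orthant and no line. The map $c\mapsto Q_c$ is upper semicontinuous, so it is continuous at a residual set of points \cite{Fort}. Fix such a point $c_0$ and put $Q:=Q_{c_0}$.

\smallskip\noindent\underline{Step 1: making $Q_c$ constant.}
Re-center at $(c_0,v_1,v_2/n,\dots,v_r/n)$. By \eqref{eqn:relations} and Lemma \ref{lem:windows}, we may assume that each $g_nu_i(c_0)$ converges in $X^\infty$. So both Siegel sections converge, and $g_nY$ converges to an affine subspace $Y^\infty\subset Z^\infty$ of the same dimension.

Let $c=\lim g_nc_n\in Y^\infty$, with $c_n\in Y$. Then $\rho_1(c_0,c_n)=0$ and $\rho_j(c_0,c_n)=O(1/n)$ for $j\geq2$. Hence $c_n\to c_0$. By Lemma \ref{lem:windows}, $g_nu_i(c_n)$ subconverges in $X^\infty$. By \eqref{eqn:relations}, any limit has the same first coordinate as $\lim g_nu_i(c_0)$, and the same remaining coordinates as $c$. So the whole sequence converges, to a point $u_i^\infty(c)$ that depends only on $c$. The relations \eqref{eqn:relations} persist, and $g_n\iota_{c_n}$ converges to the corresponding map $\iota_c^\infty$. We claim that
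\begin{equation}\label{eqn:constant_slices}
\iota_c^\infty(Q)\subset\ol{C^\infty},\qquad\{\xi:\iota_c^\infty(\xi)+v_2^\infty+\dots+v_r^\infty\in C^\infty\}\subset\operatorname{int}Q.
\end{equation}
The first inclusion holds because $Q_{c_n}\to Q$. If $\xi$ lies in the second set, then $\iota_{c_n}(\xi)+(v_2+\dots+v_r)/n\in C$ for large $n$. Letting $n\to\infty$ gives $\xi\in Q$. That set is open, so \eqref{eqn:constant_slices} follows. It is also non-empty and invariant under $\ker\iota_c^\infty$, so $\iota_c^\infty$ is injective. From now on we work in the limit and drop the superscript $\infty$.

\smallskip\noindent\underline{Step 2: the new frames.}
Let $\Delta:=\{p\in\Rb^{m+2}:p_i>0,\ \sum p_i=1\}$. For $p\in\Delta$, let $a(p):=\min\{a:(a,p)\in Q\}$. This is a finite, convex, non-positive function. For $(c,p)\in Y\times\Delta$, set
\[
z(c,p):=a(p)v_1+\sum_ip_iu_i(c).
\]
We check that $z:=z(c,p)$ lies in $X$. By \eqref{eqn:constant_slices}, $0\leq z\leq\sum_iu_i(c)$. If $r\geq2$, then $f_2^c$ vanishes on this sum, so $z\in K$ by \eqref{eqn:face_closed}. If $r=1$, then $z\in K$ by (A3). Since $f_0(z)=1$, \eqref{eqn:long_chain} gives $z+v_1+\dots+v_r\in C$. If we omit $z$ from this sum, then $f_0$ vanishes on the rest. If we omit $v_j$ with $j\geq2$, then $f_j^c$ does. If we omit $v_1$, the rest lies outside $C$ by \eqref{eqn:constant_slices}, because $(a(p),p)\in\partial Q$. So $z\in X$.

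\smallskip\noindent\underline{Step 3: they form a sheet.}
By \eqref{eqn:relations}, $\pi_1(u_i(c))$ does not depend on $c$, and
\[
\pi_1(z(c,p))=\sum_ip_i\pi_1(u_i(c)),\qquad\pi_j(z(c,p))=\pi_j(c)\quad(j\geq2).
\]
This gives (S1). It also shows that $z(c,p)$ determines $c$. As $\iota_c$ is injective, it determines $p$ as well.

To prove (S2), fix $(c,p)$ and let $(c',p')$ tend to it. Write $\rho$ for $\rho(z(c,p),z(c',p'))$. Each $u_i$ is an affine map from $Y$ to an apex set, and $\rho(u_i(c),u_i(c'))\leq\rho$ by Lemma \ref{lem:coordinates}(2). So, by Lemma \ref{lem:apex_sheet}, $u_i$ is continuous as a map to $V$, and
\[
u_i(c')=u_i(c)+D_i(c'-c)+O(\rho+|c'-c|^2)
\]
for some linear map $D_i$. Next,
\[
\rho_1(z(c,p),z(c',p'))=a(p')+\sum_ip_i'\,\rho_1(z(c,p),u_i(c)).
\]
So $a(p')$ differs by at most $\rho$ from an affine function of $p'$. Substitute these two expansions in the definition of $z(c',p')$. The cross terms $(p_i'-p_i)D_i(c'-c)$ are quadratic, so (S2) holds. Thus $z$ is a sheet of dimension $(\dim Z-m)+(m+1)$.
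\end{proof}

\section{The closing lemma}\label{sec:closing_section}

Call a Siegel section \emph{maximal} if its width is the largest that occurs in $\Kc$, and if $\dim E$ is the largest that occurs with this width. Maximal sections exist, and limits of maximal sections are maximal.

\subsection{Nearby maximal sections overlap}\label{sec:overlap}
We begin with sections whose frames share $v_1,\dots,v_r$.

\begin{lemma}\label{lem:same_facet}
Consider a convergent sequence of framed pairs. Let $Z_n,Z_n'\subset X_n$ be apex sets of split maximal sections that converge to the same apex set. If $z_n'\in Z_n'$ is a bounded sequence, then $z_n'\in Z_n$ for large $n$.
\end{lemma}
\begin{proof}
Suppose not. As $Z_n$ is split, we may relabel $v_1,\dots,v_r$ and assume that $\pi_1(z_n')\notin\pi_1(Z_n)$ for all $n$. Set $\delta_n:=\inf_{z\in Z_n}\rho_1(z_n',z)$. There are points $y_n\in Z_n$ with $\rho(z_n',y_n)\to0$. Since $Z_n$ is split, we may restrict the infimum to those $z$ with $\pi_j(z)=\pi_j(y_n)$ for $j\geq2$. By Lemma \ref{lem:windows}, it is then attained at some $z_n$. So $\delta_n>0$, $\delta_n\to0$, and $\rho_j(z_n',z_n)\to0$ for all $j$.

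Re-center at $(z_n',\delta_nv_{1,n},v_{2,n},\dots,v_{r,n})$. This divides $\rho_1$ by $\delta_n$ and leaves the other $\rho_j$ unchanged. So $g_nz_n$ subconverges, and we obtain split maximal sections with apex sets $Z^\infty,Z'^\infty\subset X^\infty$. By the definition of $\delta_n$, we have $\rho_1(v_0^\infty,\cdot)\geq1$ on $Z^\infty$. As $v_0^\infty\in Z'^\infty$, this gives $\pi_1(Z'^\infty)\not\subset\pi_1(Z^\infty)$.

Now let $w=\lim g_nw_n\in Z^\infty$, with $w_n\in Z_n$. Then $\rho(z_n',w_n)$ is bounded, and hence so is $(w_n)$. So there are $w_n'\in Z_n'$ with $\rho_j(w_n,w_n')\to0$ for $j\geq2$. Since $Z_n'$ is split, we may also arrange that $\pi_1(w_n')=\pi_1(z_n')$. Then $g_nw_n'$ subconverges to a point $w'\in Z'^\infty$ with $\pi_j(w')=\pi_j(w)$ for $j\geq2$. Thus $\pi_j(Z^\infty)\subset\pi_j(Z'^\infty)$ for $j\geq2$. Proposition \ref{prop:enlarge} now contradicts maximality.
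\end{proof}

\begin{proposition}\label{prop:overlap}
Let $(W_n,E_n)$ and $(W_n',E_n')$ be split maximal sections of $(C_n,K_n,s_n)$ and $(C_n,K_n,s_n')$, respectively. Suppose that the two sequences, together with their framed pairs, have the same limit. Then for large $n$, every $z\in Z_n$ with $\rho(v_{0,n},z)\leq2$ is a positive multiple of a point of $Z_n'$.
\end{proposition}
\begin{proof}
The symbols $\rho$ and $f^w$ will refer to the frames $s_n$. We first note that if $w_n\in Z_n$ is bounded and $w_n'\in Z_n'$, then
\begin{equation}\label{eqn:close}
f^{w_n}(w_n')\to0\quad\Longrightarrow\quad w_n'-w_n\to0.
\end{equation}
Indeed, assume $w_n\to w$. The functionals $f_{0,n}'+f^{w_n}$ converge to $f_0+f^w$, which is positive on $K\setminus\{0\}$. So $(w_n')$ is bounded. Any limit of it equals $w$, by Lemma \ref{lem:dual}(1),(2).

Suppose the conclusion fails at points $z_n\in Z_n$, which we may assume converge. For $0<\tau\leq1$, set
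\[
\Delta_n(\tau):=\frac1\tau\ \sup_{w\in Z_n,\ \rho(z_n,w)\leq\tau}\ \ \inf_{w'\in Z_n'}f^w(w').
\]
For fixed $\tau$, we have $\Delta_n(\tau)\to0$, because $Z_n$ and $Z_n'$ have the same limit. For fixed large $n$, the function $f^{z_n}$ is proper on the closed set $Z_n'$. It has no zero there, as $Z_n'$ contains no multiple of $z_n$. So $\Delta_n(\tau)\to\infty$ as $\tau\to0$. Finally, $\Delta_n(\tau/2)\leq2\Delta_n(\tau)$. Hence, given $\eta>0$, there are $\tau_n\to0$ with
\[
\eta\leq\Delta_n(\tau_n)<2\eta.
\]

Re-center at $(\tau_n^{-1}z_n,v_{1,n},\dots,v_{r,n})$. By Observation \ref{obs:h}, $(g_n)$ is bounded. So $g_nv_{j,n}'\to v_j^\infty$ for $j\geq1$. Choose $z_n'\in Z_n'$ with $f^{z_n}(z_n')\leq2\eta\tau_n$. By \eqref{eqn:close}, $f_{0,n}(z_n')\to1$. Thus $\tau_n^{-1}g_nz_n'$ subconverges to a vector $z'$ with $f_0^\infty(z')=1$. By \eqref{eqn:long_chain}, $(z',v_1^\infty,\dots,v_r^\infty)$ is a frame. So both sections converge after re-centering, and the limits share $v_1^\infty,\dots,v_r^\infty$. Their apex sets $Z_\eta,Z_\eta'\subset X^\infty$ have the following properties.
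\begin{enumerate}
\item[(i)] For each $w\in Z_\eta$ with $\rho(v_0^\infty,w)<1$, some $w'\in Z_\eta'$ has $\rho(w,w')\leq2\eta$.
\item[(ii)] Some $w\in Z_\eta$ with $\rho(v_0^\infty,w)\leq1$ does not lie in $Z_\eta'$.
\end{enumerate}
For (i), write $w=\lim\tau_n^{-1}g_nw_n$ and repeat the construction of $z'$ with $w_n$ in place of $z_n$. For (ii), take points $w_n$ that realize the supremum in $\Delta_n(\tau_n)$ up to a factor of $2$. The resulting limit $w$ satisfies $\rho(w,\cdot)\geq\eta/2$ on $Z_\eta'$.

Now let $\eta\to0$ and re-center at these limiting frames. By (i) and Lemma \ref{lem:windows}, the sets $Z_\eta$ and $Z_\eta'$ subconverge to apex sets $Z$ and $Z'$, and $Z'$ contains a non-empty open subset of $Z$. The affine subspaces $\pi(Z)$ and $\pi(Z')$ have the same dimension, so they coincide. As $\pi$ is injective on $X$, we get $Z=Z'$. Then (ii) contradicts Lemma \ref{lem:same_facet}.
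\end{proof}

\subsection{Overlapping sections have isomorphic fibers}

\begin{lemma}\label{lem:projections}
Let $(W,E)$ and $(W',E')$ be maximal sections of the same pair, possibly with different frames. Let $z\in Z$, and suppose that all points of $Z$ near $z$ are positive multiples of points of $Z'$. Then there are linear projections $P:V\to E$ and $P':V\to E'$ such that
\[
Pz=0,\qquad P\ol C=F,\qquad P'\ol C=F',\qquad PP'=P,\qquad P'P=P'.
\]
In particular, $P'$ maps $F$ isomorphically onto $F'$, with inverse $P$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:apex_sheet}, Proposition \ref{prop:straighten} and maximality, there are points $z_k\to z$ in $Z$ with $\dim z_k^\perp\leq\dim E$. Let $N_k$ be the common kernel of the elements of $z_k^\perp$. It contains $z_k$, and the open cone $C+\Rb z_k$ is invariant under translation by $N_k$. On the other hand,
\[
E\cap(C+\Rb z_k)=F^\circ,
\]
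because $C\cap(z_k+E)=z_k+F^\circ$. As $F$ contains no line, $E\cap N_k=0$. Counting dimensions gives $V=E\oplus N_k$. The projection $P_k$ onto $E$ along $N_k$ then maps $C$ into $F^\circ$.

For large $k$, a positive multiple of $z_k$ lies in $Z'$. So the same argument gives a projection $P_k'$ onto $E'$, with the same kernel $N_k$, that maps $\ol C$ onto $F'$. Both sequences of projections are bounded by Fact \ref{fact:limits}(3). We take $P$ and $P'$ to be limits along a common subsequence.
\end{proof}

\subsection{Closing up a frame}\label{sec:closing}
A \emph{marked frame} is a tuple $(C,K,s,\omega)$, where $(C,K,s)$ is a framed pair and $\omega$ is a flag of subspaces of $V$. The group $\GL(V)$ acts on all four entries, and $A$ acts on $s$ only. The flag will record the Siegel sections chosen in the course of an induction. An automorphism of a pair is \emph{regular} if it has a frame of eigenvectors with pairwise distinct eigenvalues.

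\begin{theorem}[Closing lemma]\label{thm:closing}
Every admissible family has a non-empty, closed, $(\GL(V)\times A)$-invariant set $\Rc$ of marked frames with the following property. Suppose $(C_n,K_n,s_n,\omega_n)$ and $(C_n,K_n,s_n',\omega_n')$ lie in $\Rc$ and converge to the same marked frame. Suppose $\gamma_n\in\GL(V)$ preserves $(C_n,K_n)$ and
\[
\gamma_n\omega_n'=\omega_n,\qquad\gamma_nv_{i,n}'=a_{i,n}v_{i,n}\quad(0\leq i\leq r),
\]
where $a_{i,n}/a_{i+1,n}\to\infty$ for all $i<r$. Then $\gamma_n$ is regular for large $n$.
\end{theorem}
\begin{proof}
We argue by induction on the rank $r$, and treat the case $r=1$ along the way.

\smallskip\noindent\underline{Step 1: the set $\Rc$.}
Suppose first that $r\geq2$. Let $e$ be the dimension of the fibers of maximal sections. Let $\Fc$ be the set of pairs in $\Rb^e$ that are isomorphic to $(F^\circ,F)$ for such a fiber $F$. We claim that $\Fc$ is admissible of rank $r-1$.

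A chain in $F$ is a chain in $K$ and can be extended by $v_0$. This gives (A1), and (A3) is clear. For (A2), consider a sequence of framed fibers that converges in $\Rb^e$. Add an apex to each frame, and re-center in $\Kc$ at the resulting frames. By Lemma \ref{lem:siegel_closed}, the framed fibers then converge to the fiber of a maximal section. By Fact \ref{fact:limits}(3), the two limits are isomorphic. This proves the claim.

Let $\Rc_\Fc$ be the set that the induction hypothesis provides for $\Fc$. We define $\Rc$ to consist of all marked frames $(C,K,s,(W,E,\omega_F))$ such that
\begin{itemize}
\item $(W,E)$ is a split maximal section of $(C,K,s)$, and
\item $\omega_F$ is a flag in $E$, and $(F^\circ,F,(v_1,\dots,v_r),\omega_F)$ is isomorphic to a member of $\Rc_\Fc$.
\end{itemize}
If $r=1$, then $F$ is the ray through $v_1$, and we omit $\omega_F$ and the second condition. Without the word ``split'', these conditions define a non-empty, closed, invariant set, since every frame of a fiber extends to a frame of the pair. By Lemma \ref{lem:split} and the compactness of flag varieties, $\Rc$ is also non-empty, closed and invariant.

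Now take sequences as in the statement. We assume that $n$ is large and mostly omit it from the notation. Note that $f_i\circ\gamma=a_if_i'$, $\ \gamma F'=F$ and $\gamma Z'=a_0Z$.

\smallskip\noindent\underline{Step 2: the first vertex.}
The set $U:=\{z\in Z:\rho(v_0,z)\leq1\}$ is compact and convex in the affine space $Z$, and it is bounded in $V$ uniformly in $n$. For $z\in U$, Proposition \ref{prop:overlap} gives $z/f_0'(z)\in Z'$. Hence
\[
\Phi(z):=\frac{\gamma z}{a_0f_0'(z)}\in Z,\qquad\rho(v_0,\Phi(z))=\sum_{j=1}^r\frac{a_j}{a_0}\cdot\frac{f_j'(z)}{f_0'(z)}.
\]
As $n\to\infty$, we have $f_0'\to1$ uniformly on $U$, and the last sum tends uniformly to $0$. So $\Phi(U)\subset U$. By Brouwer's theorem, $\Phi$ has a fixed point $z\in U$. Thus
\[
\gamma z=\lambda_0z,\qquad\lambda_0/a_0=f_0'(z)\to1.
\]

\smallskip\noindent\underline{Step 3: the induced automorphism of the fiber.}
By Proposition \ref{prop:overlap}, Lemma \ref{lem:projections} applies at $z$. Let $P$ and $P'$ be the resulting projections. Then $\bar\gamma:=\gamma P'|_E$ is an automorphism of $F$. It sends $Pv_j'$ to $a_jv_j$ for $j\geq1$, and $P\omega_F'$ to $\omega_F$.

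The projections $P=P_n$ are bounded by Fact \ref{fact:limits}(3), because $P(z+v_1+\dots+v_r)=v_1+\dots+v_r$. Since $P_n$ is the identity on $E_n$, any limit of $(P_n)$ is the identity on $\lim E_n=\lim E_n'$. So the two marked frames $((v_j)_{j\geq1},\omega_F)$ and $((Pv_j')_{j\geq1},P\omega_F')$ of $F$ have the same limit. We identify the spaces $E_n$ with $\Rb^e$ by a convergent sequence of isomorphisms and apply the induction hypothesis. It gives a frame $(w_1,\dots,w_r)$ of $F$ and distinct $\lambda_1,\dots,\lambda_r>0$ with
\[
\gamma P'w_j=\lambda_jw_j.
\]
If $r=1$, this holds trivially with $w_1=v_1$.

The vector $y:=\sum_{j\geq1}Pv_j'$ lies in $F^\circ$ and satisfies $\bar\gamma y\leq a_1\sum_{j\geq1}v_j\leq2a_1y$. Iterating shows that $\lambda_j\leq2a_1$. So we may assume
\begin{equation}\label{eqn:gap}
\lambda_j\leq a_0/4\quad(j\geq1),\qquad\lambda_0/a_0=f_0'(z)>1/2.
\end{equation}

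\smallskip\noindent\underline{Step 4: the remaining vertices.}
Let $(f_0,\varphi_1,\dots,\varphi_r)$ be the dual frame of $(z,w_1,\dots,w_r)$. By uniqueness of dual frames, $\varphi_j\circ P=\varphi_j$. Hence $\varphi_j(P'w_i)=\delta_{ij}$. So $\varphi_j$ and $\lambda_j^{-1}\varphi_j\circ\gamma$ both equal the $j$-th dual functional of the frame $(z,P'w_1,\dots,P'w_r)$. Therefore
\[
\varphi_j\circ\gamma=\lambda_j\varphi_j\qquad(1\leq j\leq r).
\]

The functional $\varphi:=\sum_j\varphi_j$ vanishes in $K$ only on the ray through $z$. On this ray $f_0<2f_0'$, by \eqref{eqn:gap}. By compactness, there is $M>0$ with $f_0\leq2f_0'+M\varphi$ on $K$. For $1\leq i\leq r$, the set
\[
K_i:=\{y\in K:\ \varphi_j(y)=\delta_{ij}\text{ for }1\leq j\leq r,\ \ f_0(y)\leq2M\}
\]
is compact and convex, and it contains $w_i$. For $y\in K_i$, we have $\varphi_j(\lambda_i\gamma^{-1}y)=\delta_{ij}$ and
\[
f_0(\lambda_i\gamma^{-1}y)\leq\frac{2\lambda_i}{a_0}f_0(y)+M\leq2M.
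\]
So $\lambda_i\gamma^{-1}$ maps $K_i$ into itself, and it has a fixed point $w_i^*\in K_i$. Thus $\gamma w_i^*=\lambda_iw_i^*$.

We check that $(z,w_1^*,\dots,w_r^*)$ is a frame. The functionals $\varphi_j$ show that it is a chain, so its sum lies in $C$ by \eqref{eqn:long_chain}. If we omit $w_j^*$, then $\varphi_j$ vanishes on the remaining sum. Finally, suppose $\sum_jw_j^*\in C$. Then $z\leq M'\sum_jw_j^*$ for some $M'$. Applying $\lambda_0^{-k}\gamma^k$ and letting $k\to\infty$ gives $z\leq0$, which is absurd. So we have a frame of eigenvectors, and its eigenvalues are distinct by \eqref{eqn:gap}.
\end{proof}

\section{Applications to convex cocompact groups}

Let $\Gamma$ act convex cocompactly on $\Omega$, and let $r=\rF(\Cc)$. We use the pair $(C,K)$ and the group $G$ from Section \ref{sec:slim}.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof_main}
Apply Theorem \ref{thm:closing} to the family in Example \ref{ex:ambient}. Since $\Rc$ is non-empty and $\GL_d(\Rb)$-invariant, it contains a marked frame $(C,K,s,\omega)$ of our given pair. For $t>0$, set
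\[
s^t:=(e^{rt}v_0,e^{(r-1)t}v_1,\dots,v_r).
\]
By cocompactness, there are $t_n$ with $t_{n+1}-t_n\to\infty$ and $g_n\in G$ such that $(g_ns^{t_n},g_n\omega)$ converges to a marked frame of $(C,K)$. Set
\[
(s_n,\omega_n):=(g_ns^{t_n},g_n\omega),\qquad(s_n',\omega_n'):=(s_{n+1},\omega_{n+1}),\qquad\gamma_n:=g_ng_{n+1}^{-1}.
\]
These satisfy the hypotheses of Theorem \ref{thm:closing}, with $a_{i,n}=e^{(r-i)(t_{n+1}-t_n)}$. So $\Gamma$ contains a regular element $\gamma$.

Let $(w_0,\dots,w_r)$ be a frame of eigenvectors of $\gamma$ with distinct eigenvalues $\lambda_i$. Let $(f_0,\dots,f_r)$ be its dual frame, and let $S\subset\Cc$ be the PES that it spans. Let $H$ be the centralizer of $\gamma$ in $\Gamma$.

We first show that $H$ fixes the vertices of $S$. By uniqueness of dual frames, $f_j\circ\gamma=\lambda_jf_j$. If $g\in H$, then $gw_i\in K$ is an eigenvector of $\gamma$ with eigenvalue $\lambda_i$. So $f_j(gw_i)=0$ for $j\neq i$. By Lemma \ref{lem:dual}(1),(2), $gw_i$ is a positive multiple of $w_i$.

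Next we show that $S/H$ is compact. Choose a compact set $D\subset\Cc$ with $\Gamma D=\Cc$. For $x\in S$, choose $g_x\in\Gamma$ with $g_x^{-1}x\in D$. The distance $d(x,\gamma x)$ is constant on $S$. So, by properness, the elements $g_x^{-1}\gamma g_x$ take only finitely many values $h_l^{-1}\gamma h_l$, with $h_l\in\Gamma$. Thus each $g_x$ lies in one of the cosets $Hh_l$, and $S\subset H\cdot\bigcup_lh_lD$. As $S$ is closed in $\Omega$ and $H$-invariant, $S/H$ is compact.

In logarithmic coordinates, $H$ acts on $S\cong\Rb^r$ by translations. The action is proper and cocompact. So $H$ maps onto $\Zb^r$ with finite kernel, and hence it has a finite-index subgroup isomorphic to $\Zb^r$.\qed

\subsection{Proof of Theorem \ref{thm:ranks}}\label{sec:proof_ranks}
The group $\Gamma$ contains $\Zb^r$. For $r\geq2$, this is Theorem \ref{thm:main}. For $r=1$, it holds because $\Gamma$ is an infinite hyperbolic group. Conversely, by \cite[Theorem 1.6]{IZflat}, every maximal abelian subgroup of $\Gamma$ is virtually $\Zb^{\dim S}$ for some PES $S\subset\Cc$. So the numbers in (1) and (2) agree.

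The group $\Gamma$ is quasi-isometric to $(\Cc,d)$, and an $r$-dimensional PES is isometric to an $r$-dimensional normed space. It remains to show that there is no quasi-isometric embedding $\phi:\Rb^{r+1}\to\Cc$. Suppose there is one. It is bi-Lipschitz on a sufficiently sparse lattice. Extending the inverse coordinate by coordinate, we get a Lipschitz map $\chi:\Cc\to\Rb^{r+1}$ such that $\chi\circ\phi$ is at bounded distance from the identity.

Fix a periodic triangulation of $\Rb^{r+1}$ and dilate it by a large factor $R$. Let $\phi_R:\Rb^{r+1}\to\Cc$ agree with $\phi$ at the vertices and be affine on each simplex, in a fixed affine chart containing $\ol\Omega$. Hilbert balls are convex, so the image of each simplex has diameter $O(R)$. Hence the continuous map $\chi\circ\phi_R$ moves points by $O(R)$. In particular it is surjective, and a ball of radius $R$ is covered by the images of $O(1)$ simplices.

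We claim that the image of a simplex under $\phi_R$ can be covered by $O(R^r)$ balls of radius $O(1)$. By Lemma \ref{lem:slim}(1), this image lies within a uniform distance of the union of its facets. So it suffices to cover one facet. Lift its vertices to $x_0,\dots,x_r\in C$ with $x_i\leq e^Nx_j$ for all $i,j$, where $N=O(R)$ is an integer. A point of the facet has the form $[\sum t_ix_i]$ with $t_i\geq0$ and $\max t_i=1$. Raising to $e^{-N}$ each coefficient smaller than $e^{-N}$ moves the point by a bounded distance. So does rounding each $\log t_i$ to an integer. We are left with points $[\sum e^{-n_i}x_i]$, where the $n_i$ are integers in $[0,N]$ and at least one of them is $0$. There are $O(R^r)$ such points, which proves the claim.

As $\chi$ is Lipschitz, a ball of radius $R$ in $\Rb^{r+1}$ is therefore covered by $O(R^r)$ balls of radius $O(1)$. This is impossible for large $R$.\qed

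\begin{thebibliography}{DGK24}

\bibitem[AH26]{AH} P. Azuelos and M. Hagen, \emph{Periodic quasiflats in hierarchically hyperbolic spaces}, arXiv:2608.01513 (2026).

\bibitem[BS91]{BS} V. Bangert and V. Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. 24 (1991), 605--634.

\bibitem[Ben04]{BenI} Y. Benoist, \emph{Convexes divisibles I}, in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem[Ben06]{BenIV} Y. Benoist, \emph{Convexes divisibles IV: structure du bord en dimension 3}, Invent. Math. 164 (2006), 249--278.

\bibitem[Ben60]{Benzecri} J.-P. Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960), 229--332.

\bibitem[BV25]{BV} P.-L. Blayac and G. Viaggi, \emph{Divisible convex sets with properly embedded cones}, Publ. Math. IH\'ES 141 (2025), 99--189.

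\bibitem[Bob21]{Bobb} M. Bobb, \emph{Codimension-1 simplices in divisible convex domains}, Geom. Topol. 25 (2021); arXiv:2001.11096.

\bibitem[CG96]{CG} L. Caffarelli and C. Guti\'errez, \emph{Real analysis related to the Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. 348 (1996), 1075--1092.

\bibitem[DGK24]{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); numbering as in arXiv:1704.08711.

\bibitem[For51]{Fort} M. K. Fort, Jr., \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen 2 (1951), 100--102.

\bibitem[IR26]{IR} M. Islam and G. Rago, \emph{Coarse higher medians, symmetric spaces, and convex projective geometry}, arXiv:2607.05036 (2026).

\bibitem[IZ21a]{IZflat} M. Islam and A. Zimmer, \emph{A flat torus theorem for convex co-compact actions of projective linear groups}, J. Lond. Math. Soc. 103 (2021), 470--489.

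\bibitem[IZ21b]{IZone} M. Islam and A. Zimmer, \emph{Convex co-compact groups with one dimensional boundary faces}, arXiv:2104.05056 (2021).

\bibitem[IZ23]{IZrel} M. Islam and A. Zimmer, \emph{Convex cocompact actions of relatively hyperbolic groups}, Geom. Topol. 27 (2023), 417--511.

\bibitem[Mar89]{Mar} G. A. Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups, Academic Press, 1989, 377--398.

\bibitem[PR72]{PR} G. Prasad and M. S. Raghunathan, \emph{Cartan subgroups and lattices in semi-simple groups}, Ann. of Math. 96 (1972), 296--317.

\bibitem[Ste93]{Stein} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[Vin63]{Vin} \`E. B. Vinberg, \emph{The theory of homogeneous convex cones}, Trudy Moskov. Mat. Ob\v{s}\v{c}. 12 (1963), 303--358.

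\end{thebibliography}

\end{document}
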